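\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\length}{length}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SSS}{\mathbb{S}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\SC}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Secants of definable gradient flows]{Secants of definable gradient flows: Thom's gradient conjecture in every o-minimal structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a $\CC^1$ function definable in an arbitrary o-minimal structure on the real field. We prove that the radial projection of a gradient trajectory of $f$, from any centre, has finite length, with a bound that is uniform in definable families. Hence a trajectory that tends to a point, or to infinity, has a limit direction. At a point, this was known for polynomially bounded structures and in dimension two. The result extends to subgradient flows and to Riemannian metrics satisfying a sharp Dini condition. It also gives the convergence of bounded gradient trajectories of time-dependent definable potentials.
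\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $f$ be a real analytic function near $0\in\R^n$ and let $x(t)$ be a non-constant trajectory of $-\nabla f$ having the origin as a limit point. By a classical theorem of \L ojasiewicz \cite{Loj}, the trajectory has finite length and converges to $0$. Thom conjectured that the secants $x(t)/|x(t)|$ converge too. Kurdyka, Mostowski and Parusi\'nski \cite{KMP} proved this {\em gradient conjecture} by showing that the curve $x/|x|$ has finite length. Geometrically, after the polar blowing-up of the origin the trajectory ends at a single point of the exceptional divisor.

Kurdyka \cite{Kur} extended \L ojasiewicz's theorem to all $\CC^1$ functions definable in an o-minimal structure. The corresponding extension of Thom's conjecture was taken up by Kurdyka and Parusi\'nski \cite{KP}. They proved it when the structure is polynomially bounded, and for every structure when $n=2$. The general case was left open, and we know of no later solution. For trajectories escaping to infinity, Grandjean \cite{Gra} obtained the limit of secants for semialgebraic functions. In higher dimension these proofs compare $f$ with powers of $|x|$ and rely on \L ojasiewicz exponents, which need not exist once the exponential function is definable.

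The missing case occurs in practice. The usual loss functions of machine learning involve exponentials, and their gradient trajectories often escape to infinity. Convergence in direction was proved by Ji and Telgarsky \cite{JT} for homogeneous networks and by Cai \textit{et al.} \cite{Cai} for nearly homogeneous ones, in both cases once the network separates the data.

\medskip

From now on, {\em definable} refers to a fixed, arbitrary o-minimal expansion of the real field. In its simplest form, our result reads as follows.

\begin{theorem}\label{th:simple}
Let $f$ be a definable $\CC^1$ function on an open set $U\subset\R^n$ and let $x:[0,T)\to U\setminus\{0\}$, $T\le\infty$, be a trajectory of $-\nabla f$. Then the curve $x/|x|$ has finite length. In particular, if $x(t)$ tends to $0$ or to infinity as $t\to T$, then $x(t)/|x(t)|$ has a limit.
\end{theorem}

The proof allows $f$ to be non-smooth and the curve to follow the gradient only approximately. We use the following terminology.

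\begin{itemize}
\item A {\em stratified function} in $\R^n$ is a triple $\FF=(X,\SC,f)$. Here $X\subset\R^n$ is definable, $\SC$ is a finite partition of $X$ into definable $\CC^1$ submanifolds of $\R^n$, the {\em strata}, and $f:X\to\R$ is a definable function which is $\CC^1$ on each stratum. No frontier condition is required.
\item For $p\in X$, we denote by $T_p$ the tangent space of the stratum through $p$, and by $g(p)\in T_p$ the Euclidean gradient of the restriction of $f$ to that stratum.
\item Given $\eps:X\to[0,1/2]$, a {\em descent curve with defect $\eps$} is a curve $x:I\to X$, defined on an interval, such that $x$ and $f\circ x$ are locally absolutely continuous and, for almost every $t$ with $\dot x(t)\ne0$,
\begin{equation}\label{eq:descent}
g(x(t))\ne0\quad\text{and}\quad\left|\frac{\dot x(t)}{|\dot x(t)|}+\frac{g(x(t))}{|g(x(t))|}\right|\le\eps(x(t)).
\end{equation}
\end{itemize}

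\begin{theorem}[Main result]\label{th:main}
Let $\FF=(X,\SC,f)$ be a stratified function in $\R^n$ and let $\eps:(0,\infty)\to[0,1/2]$ be definable. There is a constant $C$ such that the following holds for every $q\in\R^n$ and every descent curve $x:I\to X\setminus\{q\}$ with defect $\eps(|x-q|)$.
\begin{enumerate}[(i)]
\item For every $R>0$, the part of the curve where $|x-q|\le R$ has length at most $CR$.
\item The radial projection from $q$ satisfies
$$
\length\left(\frac{x-q}{|x-q|}\right)\le C\left(1+\int_0^\infty\eps(r)\,\frac{dr}{r}\right).
$$
\end{enumerate}
Moreover, if $(\FF,\eps)$ varies in a definable family, one constant $C$ works for all its members.
\end{theorem}

\begin{remark}
Item (i) is essentially known \cite{Kur,DK}, and the content of the theorem is item (ii). As far as we know, its uniformity is new even for polynomials. It says that the total angle swept by a gradient trajectory of a polynomial of degree $d$ in $n$ variables, seen from any point off the trajectory, is bounded in terms of $n$ and $d$ alone.
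\end{remark}

Theorem~\ref{th:simple} is the case of a single open stratum, with $q=0$ and $\eps=0$.

\medskip

The plan of the proof loosely resembles the work of Alonso-Gonz\'alez and Sanz S\'anchez on three-dimensional flows \cite{AS1,AS2}. They blow up the singular point and cut the flow near the divisor by separating surfaces whose traces on the divisor are under control. A finite planar graph without cycles then excludes recurrence. Their theorems need an analytic vector field and a hyperbolic reduction of singularities, so we use none of them. These three ingredients have analogues in our proof.

The polar blowing-up, with the coordinate $s=\log|x-q|$, maps $\R^n\setminus\{q\}$ conformally onto a cylinder and sends the divisor to $s=-\infty$. In Section~\ref{sec:background} we prove two estimates on such a cylinder. The first bounds the length of a descent curve in a slab of unit width. The second says that the slices $\{s=\text{const}\}$ of a definable manifold move with integrable speed as $s$ varies.

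In Section~\ref{sec:proof} we construct our analogue of the separating surfaces, the {\em walls}. They are the level sets of bounded functions of the form $\Psi=\psi(s,f)$. By the second estimate they approach the divisor with integrable slope, so a descent curve crosses them in a prescribed sense unless it is almost radial. While it is almost radial, it may cross them backwards very fast. The main point is to find a weight $\rho(s,f)$ for which these backward crossings have an integrable cost, while the forward ones still control the angular motion. The form $\rho\,d\psi$ is not closed, but it lives on a plane with finitely many cells. The image of the curve in that plane makes no cycles, because $f$ decreases, and Green's formula bounds the integral of $\rho\,d\psi$ along it.

Section~\ref{sec:examples} contains applications, and an example showing that the integral in Theorem~\ref{th:main} cannot be dropped.

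\section{Background on definable descent curves}\label{sec:background}

\subsection{Definable families}\label{sec:families}
We use the following standard facts \cite{vdD,vdDM}.
\begin{itemize}
\item {\em Definable choice.} A definable family of non-empty sets has a definable selection.
\item {\em Cell decomposition.} Given finitely many definable sets and functions, there is a finite decomposition into $\CC^2$ cells, compatible with the sets, on whose cells the functions are $\CC^2$. In one variable the functions can also be made monotone on each cell.
\item {\em Uniform finiteness.} The members of a definable family have a bounded number of connected components.
\end{itemize}
By Speissegger's theorem \cite{Spe}, every o-minimal expansion of the real field has an o-minimal expansion, its Pfaffian closure, in which $\exp$ is definable. We therefore assume that $\exp$ is definable.

All our data are allowed to depend definably on a parameter, which we omit from the notation. Selections and cell decompositions can be made definably in that parameter, so every object constructed below belongs to a definable family. The letter $C$ denotes constants, changing from line to line, that depend only on the initial family. In particular, the numbers of cells and of intervals of monotonicity that occur are at most $C$.

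We will use repeatedly the following consequence. If $\gamma$ is a definable map from a subset of $\R$ to a set of diameter at most $C$, then $\gamma$ is $\CC^1$ outside at most $C$ points, and
\begin{equation}\label{eq:variation}
\int|\gamma'|\le C.
\end{equation}
Indeed, each coordinate of $\gamma$ is monotone on each of at most $C$ intervals.

\subsection{Descent curves in a cylinder}\label{sec:cylinder}
Let $B\subset\R^n$ be a fixed ball, and write $p=(s,y)$ for the points of $\R\times B$. Until the end of Section~\ref{sec:proof}, we fix a stratified function $(X,\SC,f)$ with $X\subset\R\times B$ and a definable function $\eps:\R\to[0,1/2]$. A {\em descent curve} means one with defect $\eps(s)$. Theorem~\ref{th:main} will be deduced from the following statement.

\begin{theorem}\label{th:cylinder}
Every descent curve $x=(s,y):I\to X$ satisfies
$$
\length(y)\le C\left(1+\int_\R\eps\right).
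$$
\end{theorem}

Let $x$ be a descent curve and put $c(t)=f(x(t))$. If $N$ is a $\CC^1$ submanifold contained in a stratum, then
\begin{equation}\label{eq:chain}
\dot x(t)\in T_{x(t)}N\quad\text{and}\quad\dot c(t)=\langle g(x(t)),\dot x(t)\rangle\qquad\text{for almost every }t\in x^{-1}(N).
\end{equation}
To see this, note that $x^{-1}(N)$ has countably many isolated points. At any other point where both derivatives exist, they can be computed along a sequence in $x^{-1}(N)$. From \eqref{eq:descent} and \eqref{eq:chain} we get
\begin{equation}\label{eq:decrease}
\dot c\le-\tfrac12\,|g(x)|\,|\dot x|\qquad\text{almost everywhere}.
\end{equation}
Thus $c$ is non-increasing, and $\dot c<0$ at almost every time when $\dot x\ne0$.

For $p\in X$, let $T'_p=T_p\cap\ker ds$. If $u$ is a vector, $u'$ denotes its orthogonal projection onto $T_p'$. In particular $g'(p)$ is the gradient of $f$ along the slice of the stratum.

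\subsection{Length in a slab}
For $j\in\R$, put $X_j=X\cap\{j\le s\le j+1\}$. The next two statements follow the valley (or talweg) method of D'Acunto and Kurdyka \cite{DK}. Define
$$
\begin{aligned}
\nu(j,c)&=\inf\{|g(p)|\,:\,p\in X_j,\ f(p)=c\},\\
\mu(s,c)&=\inf\{|g'(p)|\,:\,p=(s,y)\in X,\ f(p)=c\},
\end{aligned}
$$
where $\inf\emptyset=\infty$, and agree that $1/\infty=0$ and $1/0=\infty$.

\begin{lemma}\label{lm:valley}
For all $j,s\in\R$,
$$
\int_\R\frac{dc}{\nu(j,c)}\le C\qquad\text{and}\qquad\int_\R\frac{dc}{\mu(s,c)}\le C.
$$
In particular, $\nu(j,\cdot)$ and $\mu(s,\cdot)$ have finitely many zeros.
\end{lemma}
\begin{proof}
For $\delta>0$ and $c\in f(X_j)$, choose definably $\gamma(c)\in X_j$ with $f(\gamma(c))=c$ and $|g(\gamma(c))|\le\nu(j,c)+\delta$. Outside finitely many values of $c$, the curve $\gamma$ is $\CC^1$ and stays locally in one stratum. There
$$
1=\Big\langle g(\gamma(c)),\frac{d\gamma}{dc}\Big\rangle\le(\nu(j,c)+\delta)\Big|\frac{d\gamma}{dc}\Big|.
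$$
By \eqref{eq:variation}, with $j$ and $\delta$ as additional parameters, $\int dc/(\nu+\delta)\le C$. Now let $\delta\to0$.

For $\mu$, choose $\gamma(c)$ in the slice. Then $d\gamma/dc\in T'_{\gamma(c)}$, so the same computation holds with $g'$ in place of $g$. Finally, a definable subset of $\R$ of measure zero is finite.
\end{proof}

\begin{proposition}\label{pro:slab}
For every descent curve $x$ and every $j\in\R$, we have $\int_{x^{-1}(X_j)}|\dot x|\,dt\le C$.
\end{proposition}
\begin{proof}
Consider the times at which $c(t)$ belongs to the finite zero set of $\nu(j,\cdot)$. At almost all of them $\dot c=0$, and hence $\dot x=0$. At almost every other time in $x^{-1}(X_j)$, inequality \eqref{eq:decrease} gives $|\dot x|\le2|\dot c|/\nu(j,c)$. Since $c$ is monotone, a change of variables and Lemma~\ref{lm:valley} conclude the proof.
\end{proof}

\subsection{The drift of a definable manifold}
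The following lemma is close to the speed estimate of Daniilidis and Drusvyatskiy \cite{DD} for definable sweeping processes.

\begin{lemma}\label{lm:drift}
Let $N\subset\R\times\R^m$ be a definable $\CC^1$ submanifold whose projection to $\R^m$ has diameter at most $C$. There is a definable function $k_N:\R\to[0,1]$ with $\int k_N\le C$ such that, whenever $p=(s,z)\in N$ and $k_N(s)<1$, the space $T_pN$ contains a vector $(1,w)$ with $|w|\le k_N(s)$.
\end{lemma}
\begin{proof}
For $p\in N$, let $\kappa(p)$ be the least norm of a vector $w$ with $(1,w)\in T_pN$, truncated at $1$. If there is no such vector, put $\kappa(p)=1$. Let $k_N(s)$ be the supremum of $\kappa$ on the slice of $N$ over $s$, or $0$ if that slice is empty. Only the bound on the integral needs a proof.

When $k_N(s)>0$, choose definably $(s,z(s))\in N$ with $\kappa(s,z(s))\ge k_N(s)/2$. For all but finitely many such $s$, the vector $(1,dz/ds)$ is tangent to $N$. Hence $k_N(s)\le2|dz/ds|$, and \eqref{eq:variation} applies.
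\end{proof}

\section{Proof of the main result}\label{sec:proof}

We work with the map
$$
\Phi:X\to\R^2,\qquad\Phi(p)=(s,f(p)),
$$
and denote by $(s,c)$ the coordinates of the plane. Subscripts $s$ and $c$ indicate partial derivatives.

\subsection{The walls}

\begin{proposition}\label{pro:walls}
There is a decomposition of $\R^2$ into $\CC^2$ cells, compatible with $\Phi(X)$, with the following property. For each open cell $E\subset\Phi(X)$ there is a definable $\CC^2$ function $\psi:E\to\R$ such that $|\psi|\le C$ and
\begin{equation}\label{eq:walls}
\psi_c(\Phi(p))\,|g'(p)|\ge1\qquad\text{for every }p\in\Phi^{-1}(E).
\end{equation}
\end{proposition}
\begin{proof}
By Lemma~\ref{lm:valley}, the set $\{\mu=0\}$ has empty interior. For $(s,c)\in\Phi(X)$ with $\mu(s,c)>0$, choose definably a point $P(s,c)=(s,Y(s,c))\in X$ with
$$
f(P(s,c))=c,\qquad|g'(P(s,c))|\le2\mu(s,c).
$$
Take a cell decomposition such that, on each open cell $E\subset\Phi(X)$, we have $\mu>0$, the map $P$ is $\CC^2$ with values in one stratum, and each $\partial_cY_i$ has constant sign. Choose $\sigma_i\in\{1,-1\}$ with $\sigma_i\,\partial_cY_i\ge0$ on $E$, and put
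$$
\psi=2\sum_{i=1}^n\sigma_iY_i.
$$
Then $|\psi|\le C$. The vector $\partial_cP=(0,\partial_cY)$ belongs to $T'_P$, so differentiating $f(P)=c$ gives $1\le|g'(P)|\,|\partial_cY|$. Therefore $\psi_c\ge2|\partial_cY|\ge1/\mu$, which implies \eqref{eq:walls}.
\end{proof}

Fix this decomposition. The cells contained in $\Phi(X)$ are of three kinds: {\em open} cells, {\em graphs} of $\CC^2$ functions $c=\phi(s)$ over open intervals, and {\em vertical} cells, those contained in a line $s=\text{const}$.

For an open cell $E$, put $\Psi=\psi\circ\Phi$ on $\Phi^{-1}(E)$. The level sets of $\Psi$ are the {\em walls} over $E$. For each stratum $M$, the set $M\cap\Phi^{-1}(E)$ is open in $M$ and $\Psi$ is $\CC^1$ on it. We do not require any matching between the functions $\psi$ of different cells.

For each graph $\Gamma$ and each stratum $M$, we partition $M\cap\Phi^{-1}(\Gamma)$ into finitely many definable $\CC^1$ submanifolds, which we call {\em thin pieces}.

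\subsection{Drift of the walls}

\begin{proposition}\label{pro:k}
There is a definable function $k:\R\to[0,1]$ with the following properties, where $J=\{s\,:\,k(s)<1/8\}$.
\begin{enumerate}[\rm(K1)]
\item The set $J$ is open, $k$ is $\CC^1$ on $J$, and $\eps\le k$. No vertical cell meets $J\times\R$.
\item If $p=(s,y)$ lies over an open cell and $s\in J$, there is $e=(1,w)\in T_p$ with $|w|\le k(s)$ and $|d\Psi(e)|\le k(s)$.
\item If $p=(s,y)$ lies in a thin piece $N$ and $s\in J$, there is $e=(1,w)\in T_pN$ with $|w|\le k(s)$.
\item Every descent curve satisfies $\int_Ik(s(t))\,|\dot x(t)|\,dt\le C(1+\int\eps)$.
\end{enumerate}
\end{proposition}
\begin{proof}
We apply Lemma~\ref{lm:drift} to the thin pieces, and to the graphs of the bounded functions $\Psi$ over the manifolds $M\cap\Phi^{-1}(E)$. These graphs are submanifolds of $\R\times\R^{n+1}$. Let $k$ be the sum of $\eps$ and of all the resulting functions $k_N$, truncated at $1$.

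We then redefine $k$ to be $1$ at finitely many points: those near which it is not $\CC^1$, the boundary points of $\{k<1/8\}$, and the abscissas of the vertical cells. This gives (K1), (K2) and (K3), together with $\int k\le C+\int\eps$.

The function $k$ is monotone on each of at most $C$ intervals, which cover $\R$ up to at most $C$ points. If $j\in\Z$ and $[j-1,j+2]$ lies in one of these intervals, the supremum of $k$ on $[j,j+1]$ is at most the integral of $k$ over one of the two adjacent unit intervals. There are at most $C$ other integers $j$. Hence
$$
\sum_{j\in\Z}\ \sup_{[j,j+1]}k\le C+2\int k,
$$
and (K4) follows from Proposition~\ref{pro:slab}.
\end{proof}

\subsection{Crossing properties of the walls}
For an open cell $E\subset\Phi(X)$, define the {\em weight}
$$
\rho=\frac{1}{\sqrt{1+k(s)^2\,\psi_s(s,c)^2}}\qquad\text{on }E\cap(J\times\R).
$$
It is a definable $\CC^1$ function with values in $(0,1]$. The next proposition is the heart of the proof.

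\begin{proposition}\label{pro:crossing}
Let $p=(s,y)\in X$ with $s\in J$ and $g=g(p)\ne0$, and write $k=k(s)$. Let $v=(\sigma,v_y)\in T_p$ be a unit vector such that $\big|v+g/|g|\big|\le k$.
\begin{enumerate}[\rm(a)]
\item If $p$ lies in a thin piece $N$ and $v\in T_pN$, then $|v_y|\le3k$.
\item If $p$ lies over an open cell, then $|v_y|\le23k-4\rho\,d\Psi(v)$, where $\rho$ is evaluated at $\Phi(p)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $e=(1,w)$ be given by (K3) in case (a) and by (K2) in case (b). Put $u=v-\sigma e$, a vector of $T'_p$. Since $|\sigma|\le1$, we have
\begin{equation}\label{eq:vy}
|v_y|\le|u|+k.
\end{equation}

\smallskip
{\em Proof of (a).} Here $u\in T_pN$ and $ds(u)=0$. Since $f=\phi(s)$ on $N$, we get $\langle g,u\rangle=0$. Hence
$$
|u|^2=\langle v+g/|g|,u\rangle-\sigma\langle(0,w),u\rangle\le2k|u|,
$$
and \eqref{eq:vy} gives the claim.

\smallskip
{\em Proof of (b).} Put
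$$
a=\frac{|g'|}{|g|},\qquad m=\psi_c\,|g|,\qquad b=|\psi_s|.
$$
By \eqref{eq:walls}, we have $\psi_c>0$ and $ma\ge1$.

The vector $(1,0)$ is orthogonal to $T'_p$, so $|e'|\le|w|\le k$. Also $\big|v'+g'/|g|\big|\le k$. Since $u=v'-\sigma e'$, we obtain
\begin{equation}\label{eq:u}
\big|u+g'/|g|\big|\le2k,\qquad\text{and hence}\qquad|v_y|\le a+3k.
\end{equation}
On $T'_p$, the differential $d\Psi$ equals $\psi_c\langle g',\cdot\rangle$. Thus (K2) and \eqref{eq:u} give
\begin{equation}\label{eq:dPsi}
d\Psi(v)=\sigma\,d\Psi(e)+\psi_c\langle g',u\rangle\le k+ma\,(2k-a).
\end{equation}

Next we compare $m$ with $b$, which depends only on $\Phi(p)$. From $d\Psi(e)=\psi_s+\psi_c\langle g,e\rangle$ and (K2),
\begin{equation}\label{eq:compare}
\big|\,b-\psi_c|\langle g,e\rangle|\,\big|\le k.
\end{equation}
As $|e|\le2$, it follows that
\begin{equation}\label{eq:b}
b\le2m+k.
\end{equation}
Suppose that $a\le1/2$. The vectors $g-g'$ and $e-e'$ lie on the line orthogonal to $T'_p$ in $T_p$. They satisfy $|g-g'|\ge\frac34|g|$ and $|e-e'|\ge ds(e-e')=1$. Therefore $|\langle g,e\rangle|\ge\frac34|g|-k|g'|\ge\frac12|g|$, and \eqref{eq:compare} gives
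\begin{equation}\label{eq:m}
m\le2(b+k)\qquad\text{if }a\le1/2.
\end{equation}

We now distinguish two cases, keeping in mind that $k<1/8$, $\rho\le1$ and $\rho kb\le1$.

\begin{itemize}
\item {\em Transversal case: $a\ge4k$.} By \eqref{eq:b} and $ma\ge1$,
$$
1/\rho\le1+kb\le1+k^2+ma/2\le2ma.
$$
Since $2k-a\le-a/2$, inequality \eqref{eq:dPsi} yields
$$
\rho\,d\Psi(v)\le k-(\rho\,ma)\,a/2\le k-a/4.
$$
\item {\em Almost radial case: $a<4k$.} Then $a<1/2$. Using $a(2k-a)\le k^2$ and \eqref{eq:m} in \eqref{eq:dPsi}, we get
$$
\rho\,d\Psi(v)\le k+2\rho k^2(b+k)\le3k+2k^3\le4k\le5k-a/4.
$$
\end{itemize}
In both cases $a\le20k-4\rho\,d\Psi(v)$. We conclude by \eqref{eq:u}.
\end{proof}

\subsection{Integrals along monotone plane curves}
It remains to bound the integral of $\rho\,d\psi$. Since this form may be unbounded near the boundary of its cell, we insert cut-off functions.

\begin{lemma}\label{lm:planar}
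Let $E\subset\R^2$ be an open $\CC^2$ cell. Let $\psi:E\to[-C,C]$ be definable and $\CC^2$, and let $\rho:E\to[0,1]$ be definable and $\CC^1$. There are $\CC^1$ functions $\zeta_\delta:\R^2\to[0,1]$, for $\delta>0$, with compact support in $E$ and tending to $1$ pointwise on $E$ as $\delta\to0$, such that
$$
\left|\int_\gamma\zeta_\delta\,\rho\,d\psi\right|\le C
$$
for every $\delta$ and every absolutely continuous curve $\gamma=(s,c):[t_0,t_1]\to\R^2$ with $c$ non-increasing.
\end{lemma}
\begin{proof}
There is a definable $\CC^2$ diffeomorphism $(z_1,z_2):E\to(0,1)^2$. Put $h=z_1(1-z_1)z_2(1-z_2)$. Let $\beta:\R\to[0,1]$ be a semialgebraic $\CC^1$ function equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Define $\zeta_\delta=\beta(h/\delta)$ on $E$, and $\zeta_\delta=0$ elsewhere. This is a definable family. The form
$$
\eta=\zeta_\delta\,\rho\,d\psi=\eta_1\,ds+\eta_2\,dc
$$
is $\CC^1$ on $\R^2$ and has compact support. By \eqref{eq:variation}, applied to $\psi(\cdot,c)$,
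\begin{equation}\label{eq:horizontal}
\int_\R|\eta_1(s,c)|\,ds\le C\qquad\text{for every }c.
\end{equation}

The function $D=\partial_c\eta_1-\partial_s\eta_2$ is, up to sign, the Jacobian of the map $(\zeta_\delta\rho,\psi):E\to[0,1]\times[-C,C]$. A point where $D\ne0$ is isolated in its fibre. By uniform finiteness, each fibre contains at most $C$ such points, independently of $\delta$. The area formula gives
\begin{equation}\label{eq:area}
\iint_{\R^2}|D|\,ds\,dc\le C.
\end{equation}

Put $\chi(s,c)=\int_{-\infty}^s\eta_1(\tau,c)\,d\tau$. This is a $\CC^1$ function, bounded by \eqref{eq:horizontal}, and
$$
\eta=d\chi-\left(\int_{-\infty}^sD(\tau,c)\,d\tau\right)dc.
$$
Consequently
$$
\left|\int_\gamma\eta\right|\le2\sup|\chi|+\int_{t_0}^{t_1}\left(\int_\R|D(\tau,c(t))|\,d\tau\right)|\dot c(t)|\,dt.
$$
Since $c$ is monotone, the last term is at most the integral in \eqref{eq:area}.
\end{proof}

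\subsection{End of the proof of Theorem~\ref{th:main}}
We first prove Theorem~\ref{th:cylinder}. It suffices to consider a descent curve $x=(s,y)$ on a compact interval $I$, with a bound independent of $I$. By \eqref{eq:decrease}, the plane curve $\gamma=\Phi\circ x=(s,c)$ has $c$ non-increasing. Put
$$
K=\int_Ik(s)\,|\dot x|\,dt,
$$
so that $K\le C(1+\int\eps)$ by (K4).

When $s\in J$ and $\dot x\ne0$, the vector $v=\dot x/|\dot x|$ satisfies the hypotheses of Proposition~\ref{pro:crossing} almost everywhere, by \eqref{eq:descent}, \eqref{eq:chain} and (K1). By (K1) again, every time in $I$ is of one of the following three types.

\begin{itemize}
\item {\em Times with $s\notin J$.} Here $|\dot y|\le|\dot x|\le8k|\dot x|$. They contribute at most $8K$ to the length of $y$.

\item {\em Times with $s\in J$ and $x$ in a thin piece.} By \eqref{eq:chain}, the velocity is tangent to that piece at almost all of them. By Proposition~\ref{pro:crossing}(a), they contribute at most $3K$.

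\item {\em Times with $s\in J$ and $\gamma$ in an open cell.} The intersections of the open cells with $J\times\R$ split into at most $C$ open cells. Let $E$ be one of them, with its functions $\psi$ and $\rho$, and let $\zeta_\delta$ be given by Lemma~\ref{lm:planar}. By \eqref{eq:chain}, we have $d\Psi(\dot x)=d\psi(\dot\gamma)$ almost everywhere on $\gamma^{-1}(E)$. Multiply the inequality of Proposition~\ref{pro:crossing}(b) by $\zeta_\delta(\gamma)|\dot x|$ and integrate:
$$
\int_I\zeta_\delta(\gamma)\,|\dot y|\,dt\le23K-4\int_\gamma\zeta_\delta\,\rho\,d\psi\le23K+C.
$$
Letting $\delta\to0$, we see that the times in $\gamma^{-1}(E)$ contribute at most $23K+C$.
\end{itemize}
Adding these contributions proves Theorem~\ref{th:cylinder}.

\medskip

Now let $\FF$, $\eps$ and $q$ be as in Theorem~\ref{th:main}, and regard $q$ as one more parameter. The map
$$
\Pi:\R^n\setminus\{q\}\to\R\times\SSS^{n-1}\subset\R\times\R^n,\qquad\Pi(x)=\left(\log|x-q|,\frac{x-q}{|x-q|}\right),
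$$
is a definable diffeomorphism. Its differential at $x$ is $|x-q|^{-1}$ times a linear isometry. It transforms $\FF$, with the point $q$ removed, into a stratified function in a cylinder. Being conformal, it carries unit velocities to unit velocities and unit gradients to unit gradients, and preserves the distance between them. Hence $\Pi\circ x$ is a descent curve with defect $\eps(e^s)$.

Since $\int_\R\eps(e^s)\,ds=\int_0^\infty\eps(r)\,dr/r$, item (ii) follows from Theorem~\ref{th:cylinder}. By Proposition~\ref{pro:slab}, the part of $x$ where $e^j\le|x-q|\le e^{j+1}$ has length at most $Ce^{j+1}$. Summing over $j=\log R-1,\ \log R-2,\dots$ gives item (i). All the constants depend only on the definable family, as explained in Paragraph~\ref{sec:families}. This proves Theorem~\ref{th:main}. \hfill$\square$

\section{Miscellaneous applications and examples}\label{sec:examples}

\subsection{The end of a descent curve}

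\begin{corollary}\label{cor:dichotomy}
Let $x:[0,T)\to X$ be a descent curve with defect zero of a stratified function in $\R^n$, and suppose that it is not eventually constant. As $t\to T$, one of the following holds.
\begin{enumerate}[(a)]
\item The curve converges to a point $q\in\R^n$, and $(x-q)/|x-q|$ converges.
\item $|x|\to\infty$, and $x/|x|$ converges.
\end{enumerate}
\end{corollary}
\begin{proof}
By \eqref{eq:decrease}, whose proof does not use the cylinder, $f$ decreases strictly along any non-constant arc of the curve. So the times spent at a given point form an interval, and the curve eventually avoids that point.

Apply Theorem~\ref{th:main}(i), with centre $0$, to a tail of the curve. If the curve is bounded, it has finite length and converges to some $q$. Otherwise it crosses each spherical shell finitely many times, so $|x|\to\infty$. Now apply Theorem~\ref{th:main}(ii) with centre $q$ or $0$, respectively.
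\end{proof}

This covers, for example, gradient flows restricted to a definable $\CC^1$ submanifold of any dimension, with the induced metric. The limit point may be a singular point of the closure of the submanifold.

\subsection{Subgradient flows}
Let $f:\R^n\to\R$ be definable and locally Lipschitz, and let $\partial f$ be its Clarke subdifferential. We use the projection formula of Bolte, Daniilidis, Lewis and Shiota \cite{BDLS}. It states that there is a finite definable $\CC^1$ stratification of $\R^n$, with $f$ of class $\CC^1$ on each stratum, such that $\partial f(p)\subset g(p)+T_p^\perp$ for every $p$.

\begin{corollary}\label{cor:clarke}
The conclusion of Corollary~\ref{cor:dichotomy} holds for every locally absolutely continuous solution of $\dot x\in-\partial f(x)$ that is not eventually constant.
\end{corollary}
\begin{proof}
The function $f\circ x$ is locally absolutely continuous. As in \eqref{eq:chain}, we have $\dot x\in T_x$ almost everywhere. By the projection formula, $\dot x=-g(x)$ almost everywhere. So $x$ is a descent curve with defect zero.
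\end{proof}

Consider a finite neural network built from affine maps, products, ReLU, sigmoid, softmax or GELU units. Its logistic, exponential or quadratic loss on a finite data set is locally Lipschitz, and is definable in the Pfaffian closure of the real field. Thus the parameters of its subgradient flow either converge, or tend to infinity with a limit direction. No homogeneity of the network and no separation of the data are needed. Unlike \cite{JT,Cai}, we make no statement about which direction is selected.

\subsection{Riemannian metrics and the Dini condition}
Let $G(x)$ be a continuous Riemannian metric near $0\in\R^n$, not necessarily definable. After a linear change of coordinates, $G(0)$ is the identity matrix $\mathrm{Id}$.

\begin{corollary}\label{cor:metric}
Suppose that $\|G(x)-\mathrm{Id}\|\le\omega(|x|)$ near $0$, where $\omega$ is definable and $\int_0\omega(r)\,dr/r<\infty$. Let $f$ be a definable $\CC^1$ function on an open set $U$. Then every trajectory of $-G^{-1}\nabla f$ in $U\setminus\{0\}$ that tends to $0$ has a limit secant.
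\end{corollary}
\begin{proof}
The function $\omega$ is eventually monotone, so it tends to $0$. Choose $r_0$ with $\omega\le1/8$ on $(0,r_0)$. In the ball of radius $r_0$ we have $|\dot x+\nabla f|\le2\omega|\nabla f|$. Hence a tail of the trajectory is a descent curve with defect $4\omega(|x|)$. Apply Theorem~\ref{th:main} with $\eps=4\omega$ on $(0,r_0)$ and $\eps=0$ elsewhere.
\end{proof}

The hypothesis holds for every H\"older continuous metric, and it is sharp. Let $\omega>0$ be definable, with $\omega(r)\to0$ as $r\to0$ and $\int_0\omega(r)\,dr/r=\infty$. For instance, take $\omega(r)=1/\log(1/r)$. In polar coordinates on the plane, put
$$
G=dr^2+\big(r\,d\theta-\omega(r)\,dr\big)^2,\qquad f=r^2/2.
$$
The metric $G$ is definable, extends continuously to the origin, and satisfies $\|G-\mathrm{Id}\|\le2\omega$ near it. The trajectories of $-G^{-1}\nabla f$ are given by $\dot r=-r$ and $d\theta/dr=\omega(r)/r$. They tend to $0$ and turn infinitely many times around it. This also shows that the integral in Theorem~\ref{th:main}(ii) is needed.

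\subsection{Time-dependent potentials}
Convergence theorems for non-autonomous gradient systems usually treat the time dependence as a perturbation that decays fast enough, as in \cite{CJ}. The uniformity in Theorem~\ref{th:cylinder} shows that no such assumption is needed when the dependence is definable.

\begin{corollary}\label{cor:time}
Let $U\subset\R^n$ be a bounded open set, let $I$ be an open interval, possibly unbounded, and let $F:I\times U\to\R$ be a definable $\CC^2$ function. There is a constant $C$ such that every solution of $\dot y=-\nabla_yF(t,y)$ has length at most $C$.
\end{corollary}
\begin{proof}
For $\delta>0$, put $f_\delta(s,y)=F(\delta s,y)-s/\delta$ on $\{\delta s\in I\}\times U$. This is a definable family. In the variables $\tau=\delta s$ and $y$, the flow of $-\nabla f_\delta$ is
$$
\dot\tau=1-\delta^2\,\partial_tF(\tau,y),\qquad\dot y=-\nabla_yF(\tau,y).
$$
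By Theorem~\ref{th:cylinder}, the component $y$ of any of its solutions has length at most $C$, independently of $\delta$. Any solution for $\delta=0$, on a compact time interval, is a uniform limit of such solutions as $\delta\to0$. Length is lower semicontinuous, so the bound passes to the limit.
\end{proof}

For example, every bounded solution of $\dot y=-\nabla f(y)-\lambda(t)\nabla h(y)$ on $[0,\infty)$ converges, whenever $f,h:\R^n\to\R$ and $\lambda:\R\to\R$ are definable and $\CC^2$. No convexity is required, and $\lambda$ may decay arbitrarily slowly or be unbounded.

\subsection{Scope of the result}
Definability cannot be replaced by the \L ojasiewicz gradient inequality. Daniilidis, Haddou and Ley \cite{DHL} constructed a convex function in the plane that satisfies this inequality and whose gradient trajectories spiral. Our theorem concerns secants only. It does not address the limit of the tangents $\dot x/|\dot x|$, or the number of intersections of a trajectory with a given definable set. We have not tried to make the constants effective.

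\end{document}
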